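# ANALYTIC HYPOELLIPTICITY AND SINGULAR CURVES

Claude

*Autonomous unpublished manuscript*

**Abstract.** Treves conjectured in 1978 that a sum of squares cannot be analytic hypoelliptic if its characteristic manifold contains a curve symplectically orthogonal to that manifold. We prove this for every analytic bracket generating distribution, of any dimension, rank and step, equipped with a generic metric. Gevrey hypoellipticity of every order $s<2$ fails as well. We also show that, up to sets of capacity zero, analytic and Gevrey hypoellipticity depend only on the span of the vector fields.

**Contents.** 1. Introduction. 2. Coordinates along a singular curve. 3. Analytic preliminaries. 4. Interpolation in the parameter. 5. Necessity: thin tubes. 6. Generic metrics. 7. Singular rays. 8. Special cases. 9. Comments.

## 1. Introduction

Let $X_1,\dots,X_r$ be real vector fields with analytic coefficients in an open set $\Omega\subset\mathbb R^n$, whose iterated brackets span every tangent space. The operator $\sum X_j^2$ is $C^\infty$ hypoelliptic [13]. It is analytic hypoelliptic if its principal symbol vanishes to exactly second order on a symplectic manifold [20],[21]. Treves [21] conjectured a converse: analytic hypoellipticity should fail whenever the characteristic manifold $\Sigma$ contains a *Treves curve*, a nonconstant smooth curve symplectically orthogonal to $T\Sigma$.

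The published evidence concerns particular geometries. Here the geometry is arbitrary, and the metric on the span of the vector fields is generic. We obtain:

- A proof of Treves' conjecture for every linearly independent system of vector fields, with a generic metric.
- The corresponding result for singular curves and singular rays of arbitrary systems.
- An invariance principle for analytic and Gevrey hypoellipticity.
- A geometric lower bound for the Gevrey exponent, which gives the optimal value in several standard examples.

**Definition.** The *span* of the $X_j$ consists of their linear combinations with real analytic coefficients. $\mathcal L(X)$ is the class of all operators
$$L=\sum_{j,k}g_{jk}X_jX_k+\sum_jb_jX_j+c\tag{1.1}$$
with real valued analytic coefficients, where $(g_{jk})$ is symmetric and positive definite.

Locally, this class contains every sum of squares of vector fields having the same span as the $X_j$. Its members are $C^\infty$ hypoelliptic by [13]. They share the characteristic variety $\Sigma\subset T^*\Omega\setminus0$, the common zero set of the symbols $\langle\xi,X_j(x)\rangle$. Denote the Hamilton fields of these symbols by $H_j$.

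**Definition.** An *abnormal extremal* is an absolutely continuous curve $\gamma:[0,1]\to\Sigma$ whose velocity is almost everywhere a linear combination of the $H_j$. Its projection to $\Omega$, if nonconstant, is a *singular curve*. A *singular ray* is a ray $\{(p,\tau\xi):\tau>0\}\subset\Sigma$ whose tangent is a linear combination of the $H_j$.

An operator $L$ is *$G^s$ hypoelliptic* in $U$ if $Lu\in G^s(V)$ implies $u\in G^s(V)$ for every open $V\subset U$. The case $s=1$ is analytic hypoellipticity. We call $L$ *$s$-regular* in $U$ if the implication holds for solutions of $Lu=0$. This weaker property persists when $s$ is increased.

A subset of $\mathbb C$ is *polar* if some subharmonic function, not identically $-\infty$, equals $-\infty$ on it. Polar sets have Hausdorff dimension zero, and are preserved by countable unions and conformal maps [18]. *Quasi-every* means all outside a polar set.

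**Theorem 1.1.** *There exists $L_*\in\mathcal L(X)$ such that for every $L\in\mathcal L(X)$ and quasi-every $z>0$, the operator $P=L+zL_*$ has the following properties.*

*(a) $P$ is not $s$-regular, for any $s<2$, in any open set that meets a singular curve. In particular, it is not analytic hypoelliptic there.*

*(b) $P$ is not analytic hypoelliptic in any open set containing the base point of a singular ray.*

The conclusions are also generic in the sense of category. After an analytic change of variables, assume $\Omega\subset(-1,1)^n$. Let $\mathcal B$ be the Banach algebra of real power series $\sum a_\alpha x^\alpha$ with norm $\sum|a_\alpha|$. Let $\mathcal O$ be the ball of symmetric matrices $g$ over $\mathcal B$ with $\sum\|g_{jk}-\delta_{jk}\|<1/2$. Taking adjoints with respect to Lebesgue measure, set
$$L_{g,c}=-\sum_{j,k}X_j^*g_{jk}X_k-c .$$

**Theorem 1.2.** *Properties (a) and (b) hold for $L_{g,c}$ for a residual set of $(g,c)\in\mathcal O\times[0,1]$. For each fixed $c$, property (a) holds for a residual set of $g$.*

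Suppose that $\Sigma$ is a manifold on which the principal symbol vanishes to exactly second order. Then the $H_j$ span the symplectic orthogonal of $T\Sigma$, so every Treves curve is an abnormal extremal. The two theorems therefore cover all Treves curves that are rays or are not contained in one fiber. If the $X_j$ are linearly independent, the hypothesis on $\Sigma$ is automatic, and no nonzero combination of the $H_j$ is tangent to a fiber. This gives the following.

**Corollary 1.3.** *Let the $X_j$ be linearly independent at each point. Then Treves' conjecture holds, in every open subset of $\Omega$, for the sub-Laplacians $L_{g,0}$ of a residual set of metrics $g$. It also holds for $L+zL_*$, for every $L\in\mathcal L(X)$ and quasi-every $z>0$.*

We do not prove that the exceptional sets are empty, so the conjecture is not settled for each individual operator.

Theorem 1.1 is deduced from Theorem 1.2 by means of the invariance principle, which has no geometric hypothesis.

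**Theorem 1.4.** *Let $L_0,L_1\in\mathcal L(X)$ and $s\ge1$. If $L_0+zL_1$ is $G^s$ hypoelliptic in $U$ for a nonpolar set of $z>0$, then so are $L_0$, $L_1$, and $L_0+zL_1$ for every $z>0$. The same holds for $s$-regularity.*

The obstruction behind (a) is more general than a singular curve.

**Definition.** Let $(x,y)\in\mathbb R^{n-1}\times\mathbb R$ be analytic coordinates with origin at $p$, and write $t=x_1$. Suppose that $Y=\theta(x)\partial_y$ belongs to the span of the $X_j$ near $p$. We say that $Y$ *has thin tubes of order $\sigma>1$* at $p$ if there are $\delta_0,C>0$, points $x^\nu\to0$, and positive numbers $R_\nu\to0$, $h_\nu\to0$, $\theta_\nu$ such that
$$R_\nu h_\nu\le C(R_\nu\theta_\nu)^\sigma\tag{1.2}$$
and such that, for $|x-x^\nu|\le R_\nu$ and $|y|\le\delta_0$, one has $|\theta(x)|\ge\theta_\nu$ and
$$\sum_j\big(|X_jt|+R_\nu|\nabla X_jt|\big)\le h_\nu .\tag{1.3}$$

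**Lemma 1.5.** *Every open set that meets a singular curve contains a point $p$, the origin of coordinates $(x,y)$ in which $\partial_y$ belongs to the span of the $X_j$ and every $X_jt$ vanishes on $\{x=0\}$. In particular, $\partial_y$ has thin tubes of order $2$ at $p$.*

**Theorem 1.6.** *Suppose that $Y$ has thin tubes of order $\sigma$ at $p$, and let $L\in\mathcal L(X)$. For quasi-every $z>0$, the operator $L+zY^2$ is not $s$-regular in any neighborhood of $p$, for any $s<\sigma$.*

When $L=\sum X_j^2$, these operators are again exact sums of squares with the same span. The exponent $2$ in (a) cannot be raised in general: if the $X_j$ and their first brackets span the tangent space, then $G^s$ hypoellipticity holds for all $s>2$ [10].

The first example supporting the conjecture is due to Baouendi and Goulaouic [2]. Métivier treated a class of operators with double characteristics [15] and an example with a singular ray [16]. Christ treated two independent vector fields in $\mathbb R^3$ [6]. Further models are analyzed in [5],[9],[12] by means of nonlinear eigenvalue problems. Hanges [11] showed that the analogue of the conjecture for germs is false. Treves later proposed a necessary and sufficient condition in terms of a stratification of $\Sigma$ [22]. Albano, Bove and Mughetti [1] disproved its sufficiency, leaving its necessity open.

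Our starting point is Christ's paper [7], where nonhypoellipticity in the plane is proved outside a pluripolar set of parameters. There the span varies with the parameter, and an eigenvalue must be known for one member of the family. Here the span is fixed, and no eigenvalue problem occurs. We examine $Y^2+zL$ as $z\to0$. If it is analytic hypoelliptic for a nonpolar set of $z$, then subharmonicity in $z$ prevents its solutions from oscillating on scales much smaller than $z^{1/2}$. Along a singular curve, the maximum principle produces solutions that oscillate on the scale $z$.

The derivation of a priori inequalities from hypoellipticity goes back to Oleĭnik and Radkevič [17]. The interpolation in Section 4 is of the kind used for separately analytic functions [19]. Stratification arguments like that of Section 2 are familiar in sub-Riemannian geometry; see [3].

## 2. Coordinates along a singular curve

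In this section we prove Lemma 1.5. We use the fact that a real analytic set is a countable union of analytic submanifolds [4].

Let $U$ be the open set. After restriction to a subinterval, the abnormal extremal $\gamma$ lies over $U$ and still has nonconstant projection. Consider the times at which $\gamma'$ exists, is a combination of the $H_j$, and has nonzero projection. They form a set $I$ of positive measure. Among the connected analytic submanifolds $M\subset\Sigma\cap T^*U$ for which $I_M=I\cap\gamma^{-1}(M)$ has positive measure, choose one of least dimension.

For $\rho\in M$ set
$$N_\rho=\Big\{u\in\mathbb R^r:\ \sum u_jH_j(\rho)\in T_\rho M\Big\}.$$
These are the kernels of an analytic bundle map, so they form an analytic vector bundle off a proper analytic subset $Z$ of $M$. By minimality, $I\cap\gamma^{-1}(Z)$ is a null set. Hence there is a nonisolated point $\tau_0$ of $I_M$ with $\gamma(\tau_0)\notin Z$. The vector $\gamma'(\tau_0)$ is tangent to $M$, so it equals $\sum u_j^0H_j$ for some $u^0\in N_{\gamma(\tau_0)}$.

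Extend $u^0$ to a local analytic section $u$ of $N$. Let $\rho(\tau)$ be the integral curve of $\sum u_jH_j$ in $M$ with $\rho(0)=\gamma(\tau_0)$. Its projection $q(\tau)$ is analytic, and $q'(0)\neq0$. Set $p=q(0)$, choose an analytic function $\eta$ near $p$ with $\eta(q(\tau))=\tau$, and define
$$Y=\sum_j(u_j\circ\rho\circ\eta)\,X_j .$$
Because the symbols of the $X_j$ vanish along $\rho$, this curve is an integral curve of the Hamilton field of $Y$.

Choose coordinates in which $Y=\partial_y$. Then $q$ is the $y$-axis, and the covector $\rho(\tau)$ is constant. It annihilates every $X_j$, and hence $\partial_y$. A linear change of the variables $x$ makes it equal to $dx_1$. Thus $X_jt=0$ when $x=0$. The last assertion of the lemma follows on taking $x^\nu=0$, $\theta_\nu=1$ and $h_\nu=CR_\nu$. $\square$

## 3. Analytic preliminaries

Fix coordinates $(x,y)$ with origin at a point $p$, and write
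$$B=B_\delta=\{|x|<\delta,\ |y|<\delta\}.$$
Norms and inner products are those of $L^2(B)$, for a fixed smooth positive density. Let $\mathcal H\subset L^2(B)$ be the closure of $C_0^\infty(B)$ in the norm $\|v\|_{\mathcal H}^2=\|v\|^2+\sum\|X_jv\|^2$.

All operators in this section have the form (1.1), with $g$ possibly only semidefinite. For such an operator $P$, one integration by parts extends $a_P(v,w)=-\langle Pv,w\rangle$ to a bounded form on $\mathcal H$. We call $P$ *$\kappa$-sectorial* if every value $a_P(v,v)$ lies in the closed sector $|\arg\zeta|\le\kappa$. We call it *coercive* if $\operatorname{Re}a_P(v,v)\ge c\|v\|_{\mathcal H}^2$ for some $c>0$.

**Lemma 3.1.** *Let $L\in\mathcal L(X)$ and $\kappa>0$. For all sufficiently small $\delta$, $L$ is coercive and $\kappa$-sectorial on $B_\delta$.*

*Proof.* Some $X_j$ does not vanish at $p$. Integration along its integral curves gives $\|v\|\le C\delta\|X_jv\|$. Therefore $a_L(v,v)$ differs from $\sum\langle g_{jk}X_kv,X_jv\rangle$ by at most $C\delta\sum\|X_jv\|^2$. $\square$

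For $0<\kappa<\pi/16$ define
$$\Gamma=\{\zeta\ne0:\ |\arg\zeta|<\pi-4\kappa\},\qquad \beta=\frac{\pi}{2(\pi-4\kappa)} .$$
Then $1/2<\beta<2/3$, and $\beta\to1/2$ as $\kappa\to0$.

**Lemma 3.2.** *Let $A,L$ be $\kappa$-sectorial, and let $L$ be coercive. For $\zeta\in\Gamma$ and $f\in L^2(B)$, the equation $-(A+\zeta L)v=f$ has a unique solution $v=G_\zeta f\in\mathcal H$. The operator $G_\zeta$ on $L^2(B)$ is holomorphic in $\zeta$, and $\|G_\zeta\|\le C/|\zeta|$ with $C$ independent of $A$.*

*Proof.* The arguments of $a_A(v,v)$ and $\zeta a_L(v,v)$ differ by at most $\pi-2\kappa$. Hence
$$|a_A(v,v)+\zeta a_L(v,v)|\ge\sin\kappa\,\big(|a_A(v,v)|+|\zeta|\,|a_L(v,v)|\big)\ge c|\zeta|\,\|v\|_{\mathcal H}^2.\tag{3.1}$$
The Lax–Milgram lemma applies. The inverse of a holomorphic family of isomorphisms is holomorphic. $\square$

In particular, let $P$ be coercive and $\varphi\in C^\infty(\overline B)$. There is a unique $u$ with $Pu=0$ and $u-\varphi\in\mathcal H$, which we call the *solution with data $\varphi$*. It is real when $\varphi$ is.

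**Lemma 3.3.** *Let $P$ be coercive. Let $v\in\mathcal H$ be real with $Pv\in L^2$, and let $0\le w\in C^\infty(\overline B)$. If $Pv\ge Pw$ almost everywhere on $\{v>w\}$, then $v\le w$.*

*Proof.* Let $F_\varepsilon(\tau)=(\tau_+^2+\varepsilon^2)^{1/2}-\varepsilon$. If $v\in C_0^\infty$, then $F_\varepsilon(v-w)\in C_0^1$ because $w\ge0$. By approximation, $F_\varepsilon(v-w)\in\mathcal H$ for every real $v\in\mathcal H$, and the chain rule holds.

Letting $\varepsilon\to0$ shows that $f=(v-w)_+$ belongs to $\mathcal H$, with $X_jf=1_{\{v>w\}}X_j(v-w)$. Consequently $a_P(f,f)=-\langle Pv-Pw,f\rangle\le0$, so $f=0$. $\square$

We say that a coercive operator $P$ *satisfies $(s,K)$* if, for every $\varphi\in C^\infty(\overline B)$, the solution $u$ with data $\varphi$ obeys
$$\sup_{B_{\delta/2}}|\partial^\alpha u|\le K^{|\alpha|+1}(|\alpha|!)^s\,\|u\|\qquad\text{for all }\alpha.\tag{3.2}$$
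This condition is unchanged when $P$ is multiplied by a positive constant.

**Lemma 3.4.** *A coercive operator that is $s$-regular in $B$ satisfies $(s,K)$ for some $K$. Among coercive operators, the condition $(s,K)$ is preserved under convergence of the coefficients in $C^1(\overline B)$.*

*Proof.* Consider the Hilbert space of all solutions of $Pu=0$ in $L^2(B)$. It is the union, over $K\in\mathbb N$, of the closed, convex, symmetric sets defined by $\sup_{B_{\delta/2}}|\partial^\alpha u|\le K^{|\alpha|+1}(|\alpha|!)^s$ for all $\alpha$. By Baire's theorem one of these contains a ball centered at $0$. This gives (3.2) with a larger $K$.

If the coefficients converge, then the solutions with fixed data converge in $L^2$, and (3.2) passes to the limit. $\square$

## 4. Interpolation in the parameter

Throughout this section $E\subset(0,\infty)$ denotes a compact nonpolar set.

**Lemma 4.1.** *There is $c\in(0,1]$, depending only on $E$ and $\kappa$, with the following property. If $F$ is holomorphic in $\Gamma$, $|F|\le1$, and $|F|\le\varepsilon\le1$ on $E$, then for all $z>0$,*
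$$|F(z)|\le\varepsilon^{\omega(z)},\qquad\text{where }\ \omega(z)=c\min(z,z^{-1})^\beta .$$

*Proof.* The map $w=\zeta^\beta$ takes $\Gamma$ onto the right half plane, and $E$ onto a compact nonpolar set $E'\subset(0,\infty)$. By Frostman's theorem [18], $E'$ carries a probability measure $\mu$ for which $\int\log|w-w'|\,d\mu(w')$ is bounded below. Thus
$$\Phi(w)=\int\log\Big|\frac{w+w'}{w-w'}\Big|\,d\mu(w')$$
is bounded by a constant $M$ in the half plane. It is harmonic off $E'$, and tends to $0$ at the imaginary axis and at infinity.

The maximum principle in the complement of $E'$ gives $\log|F|+M^{-1}\Phi\log(1/\varepsilon)\le0$. Finally, for $w>0$ the integrand defining $\Phi$ is at least $\min(w/w',w'/w)$. $\square$

Fix cutoff functions $\chi_N\in C_0^\infty(B_{\delta/2})$ with $0\le\chi_N\le1$, equal to $1$ on $B_{\delta/4}$, and satisfying $|\partial^\alpha\chi_N|\le(CN)^{|\alpha|}$ for $|\alpha|\le N$ [14, §1.4].

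**Lemma 4.2.** *Let $\zeta\mapsto u_\zeta\in L^2(B)$ be holomorphic in $\Gamma$, with $\|u_\zeta\|\le1$. Suppose that for all $\zeta\in E$ and all $\alpha$,*
$$\sup_{B_{\delta/2}}|\partial^\alpha u_\zeta|\le K^{|\alpha|+1}(|\alpha|!)^s.\tag{4.1}$$
*Then for every $z>0$ and $|\alpha|=k$,*
$$\sup_{B_{\delta/4}}|\partial^\alpha u_z|\le\Big(\frac{C(k+1)}{\omega(z)}\Big)^{s(k+n)},$$
*where $C$ depends only on $K,s,n,\delta$ and the density.*

*Proof.* There is a constant $C_1$ such that $|\widehat{\chi_Nu_\zeta}(\xi)|\le C_1$ for all $\zeta\in\Gamma$. By Leibniz's rule it may be chosen so that also
$$|\widehat{\chi_Nu_\zeta}(\xi)|\le C_1(\Lambda/|\xi|)^N\quad\text{for }\zeta\in E,\qquad\text{where }\Lambda=C_1N^s.$$
Applying Lemma 4.1 for each fixed $\xi$ yields
$$|\widehat{\chi_Nu_z}(\xi)|\le C_1\min\big(1,(\Lambda/|\xi|)^{N\omega(z)}\big).$$
Let $N$ be the least integer with $N\omega(z)\ge k+n+1$. Fourier inversion gives $|\partial^\alpha(\chi_Nu_z)|\le C\Lambda^{k+n}$. $\square$

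*Proof of Theorem 1.4.* Fix $p\in U$. For small $\varepsilon>0$, both $A=L_0-\varepsilon L_1$ and $L=L_1-\varepsilon L_0$ belong to $\mathcal L(X)$ near $p$. The operator $L_0+zL_1$ is a positive multiple of $A+\zeta L$, where $\zeta=(z+\varepsilon)/(1+\varepsilon z)$. The operators $L_0,L_1$ correspond to $\zeta=\varepsilon,\varepsilon^{-1}$.

Let $\zeta_0\in[\varepsilon,\varepsilon^{-1}]$, and suppose that $(A+\zeta_0L)u=f\in G^s$ near $p$. Fix $\kappa$. Choose $\delta$ so small that $\overline B\subset U$, that $u$ is smooth and $f\in G^s$ near $\overline B$, and that Lemma 3.1 applies to $A$ and $L$. Set
$$u_\zeta=u+(\zeta-\zeta_0)G_\zeta(Lu).$$
Then $(A+\zeta L)u_\zeta=f$. Since $|1+\zeta|\ge c(1+|\zeta|)$ in $\Gamma$, a constant multiple $\tilde u_\zeta$ of $\zeta(1+\zeta)^{-1}u_\zeta$ has norm at most $1$ there.

By hypothesis, $\tilde u_\zeta\in G^s(B)$ for a nonpolar set of $\zeta\in[\varepsilon,\varepsilon^{-1}]$. For each $K\in\mathbb N$, the set of $\zeta$ in this interval for which $\tilde u_\zeta$ obeys (4.1) is compact. One of these sets must be nonpolar. Lemma 4.2 now shows that $u=u_{\zeta_0}\in G^s(B_{\delta/4})$.

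The case $f=0$ gives the assertion about $s$-regularity. $\square$

The next proposition is the upper bound that will be contradicted.

**Proposition 4.3.** *Let $A,L$ be as in Lemma 3.2, and suppose that $A+\zeta L$ satisfies $(s,K)$ for all $\zeta\in E$. Let $0<z\le1$, and let $u$ be the solution of $(A+zL)u=0$ with data $\varphi$. Then for $|\alpha|=k$,*
$$\sup_{B_{\delta/4}}|\partial^\alpha u|\le C_k\,z^{-1-\beta s(k+n)}\big(\|\varphi\|+\|A\varphi\|+\|L\varphi\|\big),$$
*where $C_k$ is independent of $A$, $z$ and $\varphi$.*

*Proof.* Set $u_\zeta=\varphi+G_\zeta(A+\zeta L)\varphi$. By Lemma 3.2, the norm of $\zeta(1+\zeta)^{-1}u_\zeta$ is at most $C(\|\varphi\|+\|A\varphi\|+\|L\varphi\|)$ throughout $\Gamma$. Divide by this bound and apply Lemma 4.2. $\square$

## 5. Necessity: thin tubes

Let $x^\nu\to0$, $R_\nu\to0$ and $h_\nu\to0$ be sequences for which (1.3) holds. Define
$$T_\nu=B\cap\{|x-x^\nu|\le R_\nu\},\qquad \lambda_\nu=(R_\nu h_\nu)^{-1},\qquad \varphi_\nu=\cos\lambda_\nu(t-x^\nu_1).$$

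**Lemma 5.1.** *Let $L\in\mathcal L(X)$ and $C_0>0$. There is $\delta_1>0$ such that the following holds for $\delta\le\delta_1$. Let $A_\nu$ be $\kappa$-sectorial operators on $B$, as in Section 3, of the form*
$$A_\nu=a_\nu\partial_y^2+b_\nu\partial_y+\mathcal E_\nu .$$
*Assume that $|b_\nu|\le C_0a_\nu$ in $B$, that $a_\nu\ge1$ in $T_\nu$, and that $\mathcal E_\nu$ is a differential operator of order at most two with coefficients bounded by $\lambda_\nu^{-2}$. Let $u_\nu$ be the solution of $(A_\nu+R_\nu^2L)u_\nu=0$ with data $\varphi_\nu$. Then for each $k$, for all large $\nu$,*
$$\sup_{B_{\delta/4}}|\partial_t^ku_\nu|\ge\tfrac12(2\lambda_\nu/\pi)^k.$$
*The number $\delta_1$ depends on $L$ only through upper bounds for its coefficients and a lower bound for $g$ near $p$.*

*Proof.* We drop the index $\nu$, except from $x^\nu$, and assume it to be large. Take $\delta\le\delta_0$ so small that $L$ is coercive and $C_0\delta\le1/4$. Write $P=A+R^2L$ and $u=\varphi+v$. Then $v\in\mathcal H$, $Pv=-P\varphi$, and $u$ is smooth in $B$.

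We first bound $v$ in all of $B$. The function
$$\psi=2-\frac{|x|^2+y^2}{2\delta^2}$$
lies between $1$ and $2$. Since some $X_j(p)\ne0$, we have $L\psi\le-c\delta^{-2}$ for small $\delta$. Moreover,
$$(a\partial_y^2+b\partial_y)\psi=-\delta^{-2}(a+by)\le0,\qquad |\mathcal E\psi|\le C\delta^{-2}R^2h^2.$$
Hence $P\psi\le0$. Apply Lemma 3.3 to $\pm v$ with the comparison functions $\psi\mp\varphi$. This gives
$$|v|\le3\quad\text{in }B.\tag{5.1}$$

We next work in the tube $T$. There (1.3) gives $|X_jt|\le h$ and $|X_iX_jt|\le Ch/R$, so
$$R^2|L\varphi|\le CR^2\big(\lambda^2h^2+\lambda h/R+1\big)\le C.$$
Neither $\varphi$ nor $|x-x^\nu|^2$ depends on $y$. Therefore in $T$,
$$|P\varphi|\le C_1,\qquad\big|P\big(R^{-2}|x-x^\nu|^2\big)\big|\le C_1,$$
with $C_1$ independent of $\nu$ and $\delta$. Also in $T$,
$$P(\delta^2-y^2)=-2(a+by)+O(R^2)\le-1.$$
Set
$$w=5C_1(\delta^2-y^2)+4R^{-2}|x-x^\nu|^2 .$$
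Then $w\ge0$ in $\overline B$, and $Pw\le-C_1\le-|Pv|$ in $T$. By (5.1), the set $\{|v|>w\}$ is contained in $T$. A second application of Lemma 3.3 yields $|v|\le w$.

Require finally that $5C_1\delta^2\le1/4$. Consider the points
$$q_i=(x^\nu+i\pi\lambda^{-1}e_1,\ 0),\qquad 0\le i\le k.$$
They lie in $B_{\delta/4}$, and $w(q_i)\le1/4+4k^2\pi^2h^2\le1/2$. Since $\varphi(q_i)=(-1)^i$, we obtain $(-1)^iu(q_i)\ge1/2$. The $k$-th difference of $u$ at these points thus has modulus at least $2^{k-1}$. It is at most $(\pi/\lambda)^k\sup|\partial_t^ku|$. $\square$

*Proof of Theorem 1.6.* Suppose that the conclusion fails for a nonpolar set of $z$. By countability, there are a single $s<\sigma$ and a single neighborhood of $p$ in which $Y^2+\zeta L$ is $s$-regular for a nonpolar set of $\zeta=1/z$.

Choose $\kappa$ so that $2\beta s<\sigma$, and use the density $dx\,dy$. The operator $A=Y^2=\theta(x)^2\partial_y^2$ then has $a_A(v,v)\ge0$. Choose $\delta$ so that $B$ lies in the given neighborhood and Lemmas 3.1 and 5.1 apply. By Lemma 3.4, for some $K$ the set
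$$E=\{\zeta\in[K^{-1},K]:\ A+\zeta L\text{ satisfies }(s,K)\}$$
is compact and nonpolar.

Apply Lemma 5.1 with $A_\nu=\theta_\nu^{-2}A$. Then $u_\nu$ is the solution of $(A+z_\nu L)u_\nu=0$ with data $\varphi_\nu$, where $z_\nu=(R_\nu\theta_\nu)^2\to0$. Comparison with Proposition 4.3 gives, for each $k$ and all large $\nu$,
$$\lambda_\nu^{k-2}\le C_k\,z_\nu^{-1-\beta s(k+n)}.\tag{5.2}$$
By (1.2), $\lambda_\nu\ge cz_\nu^{-\sigma/2}$. Hence $\sigma(k-2)\le2+2\beta s(k+n)$ for every $k\ge2$. This is false for large $k$. $\square$

## 6. Generic metrics

We now prove the assertions of Theorem 1.2 concerning (a). The vector field supplied by Lemma 1.5 is defined only near a point, so its coefficients must be approximated by elements of $\mathcal B$.

Fix a rational $s\in[1,2)$, and a member $U$ of a countable base for the topology of $\Omega$ that meets a singular curve. Let $p\in U$ and $Y=\partial_y=\sum f_jX_j$ be given by Lemma 1.5. Choose $\kappa$ so that $\beta s<1$. As density we use the Lebesgue measure of the original coordinates. For small $\delta$, all the operators $L_{g,c}$ are then symmetric and coercive on $B_\delta\subset U$, and their coefficients are uniformly bounded.

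Let $f_j^\nu$ be the Taylor polynomial of $f_j$ at $p$ of degree $\nu\ge1$, in the original coordinates. By Cauchy's inequalities there is $D>1$, independent of $\nu$ and of small $\delta$, such that
$$\|f_j^\nu\|_{\mathcal B}\le D^\nu,\qquad\|f_j-f_j^\nu\|_{C^1(B_\delta)}\le(D\delta)^\nu.$$
Set $Y_\nu=\sum f_j^\nu X_j$. Then
$$A_\nu:=-Y_\nu^*Y_\nu=\partial_y^2+(\operatorname{div}Y)\partial_y+\mathcal E_\nu,$$
where the coefficients of $\mathcal E_\nu$ are $O((D\delta)^\nu)$. Fix $\delta$ so small that Lemma 5.1 applies to every $L_{g,c}$, with $C_0$ a bound for $|\operatorname{div}Y|$, and so that
$$D\delta^{1/5}<1,\qquad \delta^{-2/5}>\big(D^2\delta^{-2/5}\big)^{\beta s}.\tag{6.1}$$

**Lemma 6.1.** *For each $K$ and each $c\in[0,1]$, the set of $g\in\mathcal O$ for which $L_{g,c}$ satisfies $(s,K)$ has empty interior.*

*Proof.* Suppose that it contains the ball of radius $\varepsilon$ about $g$. Put
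$$L=L_{g,c},\qquad\eta_\nu=\varepsilon/(2r^2D^{2\nu}).$$
For $\zeta\in E=[1,2]$ we have $\eta_\nu A_\nu+\zeta L=\zeta L_{g',c}$, where $g'_{jk}=g_{jk}+\zeta^{-1}\eta_\nu f_j^\nu f_k^\nu$. The matrix $g'$ belongs to the ball. Thus Proposition 4.3 applies to $A=\eta_\nu A_\nu$, with constants independent of $\nu$.

Take $x^\nu=0$, $R_\nu=\delta^{\nu/5}$ and $h_\nu=CR_\nu$. Then $\lambda_\nu$ is a constant multiple of $\delta^{-2\nu/5}$. By the first inequality in (6.1), the coefficients of $\mathcal E_\nu$ are bounded by $\lambda_\nu^{-2}$ for large $\nu$, so Lemma 5.1 applies. We obtain (5.2) with $z_\nu=\eta_\nu R_\nu^2$, which is a constant multiple of $(D^{-2}\delta^{2/5})^\nu$.

Take $\nu$-th roots and let $\nu\to\infty$. Then take $k$-th roots and let $k\to\infty$. The result contradicts the second inequality in (6.1). $\square$

By Lemma 3.4 the condition $(s,K)$ is closed in $(g,c)$. It therefore defines a nowhere dense set, both in $\mathcal O\times[0,1]$ and in each slice $c=\text{constant}$. Every parameter for which $L_{g,c}$ is $s$-regular in $U$ belongs to one of these sets, for some $K\in\mathbb N$. Taking the union over $K$, $s$ and $U$ proves the assertions concerning (a).

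## 7. Singular rays

Along a singular ray the base point is stationary, and the obstruction is a transfer between frequencies.

Fix a member $U$ of the countable base that contains the base point $p$ of a singular ray. Choose affine coordinates $(x,t)\in\mathbb R^{n-1}\times\mathbb R$, with origin at $p$, such that the ray is generated by $dt$. The hypothesis provides a combination $Y=\sum f_jX_j$ with constant coefficients whose Hamilton field at $(p,dt)$ is radial and nonzero. After normalizing $Y$, we have
$$Y(p)=0,\qquad Yt=t+O(|x|^2+t^2),\qquad X_jt=O(|x|+|t|).\tag{7.1}$$

Define $B$ as before, with $t$ in place of $y$. Take $\delta<1/2$ so small that $\overline B\subset U$ and all the $L_{g,c}$ are coercive. Let $\mathbb D$ be the unit ball of $\mathbb C^n$. Consider the following condition on $P=L_{g,c}$: whenever $f$ is bounded and holomorphic in $\mathbb D$, the solution $v\in\mathcal H$ of $-Pv=f$ obeys
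$$\sup_{B_{\delta/2}}|\partial^\alpha v|\le K^{|\alpha|+1}|\alpha|!\,\sup_{\mathbb D}|f|\qquad\text{for all }\alpha.\tag{7.2}$$
As in Lemma 3.4, this condition is closed in $(g,c)$. By Baire's theorem in the space of such $f$, it holds for some $K$ if $P$ is analytic hypoelliptic in $U$. The next lemma therefore completes the proof of Theorem 1.2.

**Lemma 7.1.** *For each $K$, the set of $(g,c)$ for which (7.2) holds has empty interior.*

*Proof.* Suppose that $(g,c)$ is an interior point, with $c<1$. Put $L=L_{g,c}$ and $A=-\eta(Y^*Y+1)$. If $\eta>0$ is small, then (7.2) holds for $A+\zeta L$ for all $\zeta\in E=[1,2]$. Fix $\kappa$. By (3.1), $\|G_\zeta\|\le(\eta\sin\kappa)^{-1}$ throughout $\Gamma$.

*Step 1. Separated frequencies interact weakly.* Let $f,f'\in L^2(\mathbb R^n)$ have norms at most $1$. Suppose that $\hat f$ is supported where $|\xi|\le\Lambda$, and $\widehat{f'}$ where $|\xi|\ge M\Lambda$, with $\Lambda\ge1$. Then $\sup_{\mathbb D}|f|\le Ce^{2\Lambda}$. Take $N=\lceil\Lambda\rceil$. For $\zeta\in E$, (7.2), Leibniz's rule and Plancherel's theorem give
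$$|\langle\chi_NG_\zeta f,f'\rangle|\le Ce^{2\Lambda}\Big(\frac{CN}{M\Lambda}\Big)^N\le e^{-\Lambda},$$
provided that $M$ is a sufficiently large constant, which we now fix. By Lemma 4.1,
$$|\langle\chi_NG_zf,f'\rangle|\le C\exp(-c'z^\beta\Lambda)\qquad\text{for }0<z\le1.\tag{7.3}$$

*Step 2. Rescaling.* For large $\lambda$, set $\varrho=\lambda^{-2/3}$ and $z=\lambda^{-3/2}$. For a Schwartz function $V$ define
$$V_\lambda(x,t)=(\lambda\varrho^{1-n})^{1/2}\,V(x/\varrho,\lambda t).$$
This rescaling preserves inner products on $\mathbb R^n$. Since $\lambda\varrho\to\infty$ and $\lambda\varrho^2\to0$, (7.1) shows that in the rescaled variables $Y$ converges to a linear vector field
$$Y_0=t\partial_t+Sx\cdot\partial_x,$$
where $S$ is a constant matrix, while each $\varrho X_j$ remains bounded. These statements hold for the coefficients and their first derivatives, with bounds of polynomial growth in the rescaled variables.

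Fix $\chi\in C_0^\infty(B)$ equal to $1$ near $p$. Because $z/\varrho^2\to0$, it follows that
$$-(A+zL)(\chi V_\lambda)=\eta\big((1+Y_0^*Y_0)V\big)_\lambda+o(1)\quad\text{in }L^2(B).\tag{7.4}$$

*Step 3. Choice of $V$.* Let $\tau$ be the variable dual to $t$. Choose $W\ne0$ with $0\le\hat W\in C_0^\infty(\{1<\tau<2\})$. For a nonnegative $a\in C_0^\infty(\mathbb R)$ set
$$V=\int a(\vartheta)\,W\circ\exp(\vartheta Y_0)\,d\vartheta .$$
The Fourier transform of $W\circ\exp(\vartheta Y_0)$ is nonnegative, and is compactly supported where $e^\vartheta\le\tau\le2e^\vartheta$. Applying $1+Y_0^*Y_0$ to $V$ replaces $a$ by $a-a''+da'$, where $d=\operatorname{div}Y_0$.

The equation $a-a''+da'=0$ has a positive exponential solution. Let $a$ agree with it on $[-\ell,\ell]$, where $e^\ell=3M$. Then $\langle V,W\rangle>0$, and
$$(1+Y_0^*Y_0)V=F^-+F^+,$$
where $\widehat{F^-}$ and $\widehat{F^+}$ are smooth and compactly supported in $\{0<\tau\le2e^{-\ell}\}$ and $\{\tau\ge e^\ell\}$, respectively.

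*Step 4. The contradiction.* By (7.4) and the uniform bound on $G_z$,
$$\chi V_\lambda=\eta G_z(F_\lambda^-+F^+_\lambda)+o(1).$$
Since $G_z$ is self-adjoint, pairing with $W_\lambda$ gives
$$\langle V,W\rangle=\eta\langle G_zF_\lambda^-,W_\lambda\rangle+\eta\langle F_\lambda^+,G_zW_\lambda\rangle+o(1).$$
For large $\lambda$, the Fourier transforms of $F_\lambda^-$, $W_\lambda$ and $F_\lambda^+$ are supported respectively in
$$|\xi|\le\lambda/M,\qquad\lambda\le|\xi|\le3\lambda,\qquad|\xi|\ge3M\lambda .$$
These functions concentrate at $p$, so inserting $\chi_N$ changes the two inner products by $o(1)$. Both therefore tend to $0$ by (7.3), because $z^\beta\lambda=\lambda^{1-3\beta/2}\to\infty$. This contradicts $\langle V,W\rangle>0$. $\square$

*Proof of Theorem 1.1.* By Theorem 1.2, some $L_*=L_{g,c}$ has properties (a) and (b). Let $L\in\mathcal L(X)$. For each basic open set $U$ meeting a singular curve, and each rational $s<2$, Theorem 1.4 shows that $L+zL_*$ is $s$-regular in $U$ only for a polar set of $z$. The same holds for analytic hypoellipticity in each basic open set containing the base point of a singular ray. The union of these countably many polar sets is polar. $\square$

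## 8. Special cases

Theorem 1.6 also detects obstructions that are not Treves curves. For integers $1<l<m$, the Oleĭnik–Radkevič operator
$$\partial_1^2+x_1^{2(l-1)}\partial_2^2+x_1^{2(m-1)}\partial_3^2\tag{8.1}$$
has a symplectic characteristic manifold. Take $Y=x_1^{l-1}\partial_2$, $t=x_3$, and tubes of radius $R$ centered where $x_1=2R$. Then $\theta_\nu=R^{l-1}$ and $h_\nu\approx R^{m-1}$, so $\sigma=m/l$. This is the optimal exponent found for (8.1) in [8].

For integers $1<k<l<m$, the operator of Albano, Bove and Mughetti is
$$\partial_1^2+\partial_2^2+x_1^{2(k-1)}(\partial_3^2+\partial_4^2)+x_2^{2(l-1)}\partial_3^2+x_2^{2(m-1)}\partial_4^2 .$$
Its Poisson stratification consists of a single symplectic stratum. Take $Y=x_2^{l-1}\partial_3$, $t=x_4$, and tubes of radius $R$ centered where $x_1=0$ and $x_2=R^{(k-1)/(m-1)}$. Then $\theta_\nu\approx R^{(k-1)(l-1)/(m-1)}$ and $h_\nu\approx R^{k-1}$, so
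$$\frac1\sigma=\frac1k+\frac{k-1}{k}\cdot\frac{l-1}{m-1}.$$
This is the optimal exponent found in [1].

In both cases Theorem 1.6 extends the lower bound to $L+zY^2$, for quasi-every $z$, where $L$ has the same span and an arbitrary analytic metric and lower order terms.

The exceptional set disappears when the operators $L+zY^2$ are all equivalent to $L$ under changes of coordinates fixing $p$. This happens for (8.1), by dilation of $x_2$. It also happens for $\partial_x^2+(\partial_y+x^{m-1}\partial_t)^2$ with $m\ge3$, by dilation of $(y,t)$. The known failure of analytic hypoellipticity for these operators is thus recovered without any spectral theory.

## 9. Comments

1. The criteria for analytic hypoellipticity proposed in [7] and [22] depend only on the span of the vector fields. Theorem 1.4 establishes such invariance up to polar sets. If it holds without exception, then Lemma 1.5 and Theorem 1.6 give Treves' conjecture for every sum of squares of linearly independent vector fields.

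2. Subharmonicity alone cannot remove the exceptional set. Smallness of a bounded holomorphic function at one point gives no control elsewhere, so Lemma 4.1 has no analogue for a single value of $z$.

3. Three kinds of curves lie outside the scope of Theorem 1.1: curves in a single fiber other than rays; Treves curves that are not abnormal extremals, which can occur when the principal symbol vanishes to higher order; and null curves of deeper Poisson strata that are not abnormal extremals. Section 8 shows that thin tubes account for some curves of the last kind.

4. The order of thin tubes is in general only a lower bound for the Gevrey exponent. Lemma 1.5 gives the value $2$ for every singular curve, however many brackets vanish along its abnormal lift.
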